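\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B(\infty)}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Ns}{\mathsf N}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\WF}{\mathbf{WFinMod}}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator*{\res}{res}

\begin{document}
\title[The Grothendieck ring of weight-finite modules]{The Grothendieck ring of weight-finite modules over quantum toroidal algebras}
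\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Grothendieck ring and the irreducible $q$-characters of the category of weight-finite modules over the quantum toroidal algebra of any simple Lie algebra of rank at least two. The ring is the coordinate ring of a pro-unipotent subgroup of a simply laced affine Kac--Moody group, and the classes of the simple modules are elements of the dual canonical basis. The $q$-character of a simple module is the expansion of the corresponding basis element in generalized minors. The proof truncates modules to intervals of spectral parameters, where they are governed by quiver Hecke algebras and by the twist automorphism of a unipotent cell.
\end{abstract}

\maketitle

\section{Introduction}
Two kinds of results describe the finite-dimensional modules over a quantum affine algebra. The first is the classification of the simple ones by Drinfel'd polynomials \cite{CP}. The second concerns the Grothendieck ring. The $q$-character map embeds it in a ring of Laurent polynomials, and it is a polynomial ring \cite{FR}. For suitable subcategories in simply laced types, Hernandez and Leclerc identified it with the coordinate ring of a unipotent group, in such a way that the simple modules become the dual canonical basis \cite{HL2}. Results of the second kind are the ones that compute irreducible characters and tensor product multiplicities.

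For quantum toroidal algebras, Grothendieck rings and characters have been studied for highest weight modules; see \cite{Na,H1,La,Ne,Si}. Mounzer and Zegers \cite{MZ} proposed a different analogue of the finite-dimensional modules, namely the \emph{weight-finite} ones, which have finitely many weights modulo the null root. They studied the simple weight-finite modules in type $\mathfrak a_1$ and asked for the structure of the Grothendieck ring. A non-trivial simple weight-finite module has neither a highest nor a lowest weight, so highest weight methods do not apply directly. In higher rank, the literature consists of constructions of particular families. In type $A$ there are Schur duality \cite{VV1}, vector representations and extremal loop weight modules \cite{FJMM,H2,Ma1}, and thin modules \cite{FM}. In types $D$, $E_6$ and $E_7$ there are the examples of Mansuy \cite{Ma2} and Laurie; see \cite[\S1.1]{La}.

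We answer the question of Mounzer and Zegers for every simple Lie algebra $\mathfrak g$ of rank at least two. The spectral parameters determine a simply laced affine Lie algebra, a periodic infinite reduced word in its Weyl group, and a linear form $\partial$ on its root lattice. Let $\Ns^\reg$ be the pro-unipotent group attached to the positive roots on which $\partial$ vanishes. Our main result, theorem \ref{thm:main}, is a ring isomorphism
$$\C\otimes K_0(\WF)\;\cong\;\C[\Ns^\reg]$$
that takes the classes of the simple modules to elements $\phi_b$ of the dual canonical basis. In particular, the Grothendieck ring is a polynomial ring. The theorem also gives every irreducible $q$-character: one writes $\phi_b$ as a Laurent polynomial in the generalized minors $\Delta_k$ of the word and substitutes
$$Y_k=\Delta_{k^-}/\Delta_k\,.$$
Thus all irreducible characters and all structure constants are computed by the canonical basis. For instance, the ring for $\mathfrak g=E_8$ is built from the loop algebra of a Levi subalgebra of type $A_1\times A_2\times A_4$, and the ring for $\mathfrak g=G_2$ from one of type $A_1\times A_4$ inside $E_6$.

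The proof uses several known ideas. Truncated $q$-characters come from \cite{HL1}, and the construction of modules as limits from \cite{HJ}. The passage from the difference operators of \cite{GKLO,FT} to quiver Hecke algebras is due to Kamnitzer, Tingley, Webster, Weekes and Yacobi \cite{KTWWY}. Its non simply laced version, with the unfolding of \cite{NW}, is due to Varagnolo and Vasserot \cite{VV3}. We prove the variant we need in the appendix. These difference operators do not produce weight-finite modules. The main new point is that weight-finite modules are obtained from them by the twist automorphism of \cite{BZ,KO}, and that moving the end of the truncation is Saito's reflection \cite{Sa}.

Three restrictions should be stated. Type $\mathfrak a_1$ is not covered, because the $\ell$-roots of the algebra of \cite{MZ} are not independent. As in \cite{HL1}, we confine the spectral parameters to one lattice. As in \cite{H1}, the product on the Grothendieck group is the product of $q$-characters; we prove that it has non-negative structure constants, but we do not construct a tensor product functor.

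Section \ref{sec:wf} defines the category. Section \ref{sec:can} recalls the dual canonical basis, singles out its regular part and states the main theorem. Section \ref{sec:trunc} computes the characters of truncated modules. In section \ref{sec:struct} we attach a regular basis element to each simple weight-finite module. In section \ref{sec:constr} we construct the modules and finish the proof.

\subsection*{Notations and conventions}
We work over $\C$. The number $q=e^{\hbar}$ is not a root of unity, and $\sh(x)=e^{x/2}-e^{-x/2}$. Intervals $[a,c]$ consist of integers. We let $\mathfrak g$ be a simple Lie algebra of rank at least two, and $(C_{ij})_{i,j\in I}$ the Cartan matrix of its untwisted affinization $\dot{\mathfrak g}$. The $d_i$ are the minimal positive integers making $B_{ij}=d_iC_{ij}$ symmetric, and $d=\max d_i$. The $\nu_i>0$ are the dual Kac labels, so that $\sum_i\nu_iC_{ij}=0$.

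\section{Weight-finite modules}\label{sec:wf}
\subsection{The quantum toroidal algebra}
\begin{defn}
The quantum toroidal algebra $U$, with trivial central charge, is generated by the coefficients of $x_i^\pm(z)=\sum_{n\in\Z}x^\pm_{i,n}z^{-n}$ and $\psi_i^\pm(z)=\sum_{n\in\N}\psi^\pm_{i,\pm n}z^{\mp n}$, for $i\in I$. The $\psi^\pm_{i,\pm n}$ commute, $\psi^+_{i,0}\psi^-_{i,0}=1$, and
\begin{align}
(z-q^{\pm B_{ij}}z')\,\psi^\epsilon_i(z)x_j^\pm(z')&=(q^{\pm B_{ij}}z-z')\,x_j^\pm(z')\psi_i^\epsilon(z)\,,\label{eq:px}\\
(z-q^{\pm B_{ij}}z')\,x^\pm_i(z)x_j^\pm(z')&=(q^{\pm B_{ij}}z-z')\,x_j^\pm(z')x_i^\pm(z)\,,\label{eq:xx}\\
[x_i^+(z),x_j^-(z')]&=\delta_{ij}\,\delta(z/z')\,\frac{\psi_i^+(z)-\psi_i^-(z)}{q^{d_i}-q^{-d_i}}\,,\label{eq:pm}
\end{align}
for $\epsilon=\pm$. The $x^+$, and likewise the $x^-$, also satisfy the Drinfel'd--Serre relations \cite{H1}. We let $U^0$ be the subalgebra generated by the $\psi^\pm_{i,\pm n}$, and $U_i$ the subalgebra generated by $U^0$ and the $x^\pm_{i,n}$ for a fixed $i$.
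\end{defn}

\subsection{Positions and monomials}
The \emph{colour} of $(i,p)\in I\times\Z$ is $(i,p\bmod 2d_i)$. The colours of $(i,p)$ and $(j,p')$ are \emph{adjacent}, written $\sim$, if $C_{ij}<0$ and $p-p'$ is an odd multiple of $\min(d_i,d_j)$. Fix a connected component $J$ of this graph. It is a simply laced affine Dynkin diagram, listed in remark \ref{rem:table}.

The pairs with colour in $J$ are called \emph{positions}. Their set is stable under $p\mapsto p+2$. We number them by $k\in\Z$, and write $(i(k),p(k))$ for the $k$-th position and $\iota(k)$ for its colour. We choose the numbering so that $p(k)$ is non-decreasing, $p(-1)<0\leq p(0)$, and the shift $p\mapsto p+2d$ is $k\mapsto k+P$ for some $P$. We write $k^+$ and $k^-$ for the next and previous positions of colour $\iota(k)$, and $k_\iota$ for the last position before $k$ of colour $\iota$.

A \emph{monomial} is a finite product $m=\prod_kY_k^{u_k(m)}$. We regard it as an $I$-tuple of rational functions. For $k=(i,p)$, the $i$-th entry of $Y_k$ is $q^{d_i}(z-q^{p-d_i})/(z-q^{p+d_i})$ and the others are $1$. Put $z_k=q^{p(k)+d_{i(k)}}$ and
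$$A_k=Y_kY_{k^+}\prod_{k<l<k^+,\ \iota(l)\sim\iota(k)}Y_l^{-1}\,.$$
The $j$-th entry of $A_k$ is $(q^{B}z-z_k)/(z-q^{B}z_k)$ with $B=B_{i(k)j}$. The order of the $i(k)$-th entry of $m$ at $z_k$ is
$$\ord_k(m)=u_{k^+}(m)-u_k(m)\,.$$
We write $m\leq m'$ if $m'/m$ is a product of $A_k$'s. The \emph{level} $\lev(m)=\sum_ku_k(m)\nu_{i(k)}$ vanishes on every $A_k$.

For $\lambda:\Z\to\Z$, the exponent of $Y_k$ in the formal product $\prod_lA_l^{\lambda(l)}$ is
$$D\lambda(k)=\lambda(k^-)+\lambda(k)-\sum_{\iota\sim\iota(k)}\lambda(k_\iota)\,.$$
Solving recursively, we find a unique $\lambda_m$ vanishing far to the left with $D\lambda_m=u(m)$, and a unique $\rho_m$ vanishing far to the right with $D\rho_m=-u(m)$. Multiplying $m$ by $A_k$ adds $1$ to $\lambda_m(k)$ and subtracts $1$ from $\rho_m(k)$. In particular, the $A_k$ are independent. Say that $m$ is \emph{supported} in a set if it only involves $Y_k$ with $k$ in that set. Then
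\begin{equation}\label{eq:supp}
\begin{aligned}
m\text{ is supported in }[a,\infty)&\iff\lambda_m(k)=0\text{ whenever }k<a\,,\\
m\text{ is supported in }(-\infty,c]&\iff\rho_m(k)=0\text{ whenever }k^+>c\,.
\end{aligned}
\end{equation}

\subsection{The category $\WF$}
\begin{defn}
A $U$-module $M$ is \emph{$\ell$-weight} if $U^0$ acts locally finitely and $M=\bigoplus_mM_m$. Here $m$ runs over monomials, and $M_m$ is the generalized eigenspace on which $\psi_i^\pm(z)$ has as eigenvalue the expansion of the $i$-th entry of $m$. We call $M$ \emph{weight-finite} if, in addition, the $\psi^+_{i,0}$ have finitely many eigenvalues. The category $\WF$ consists of the weight-finite modules of finite length. When the $M_m$ are finite-dimensional, we put $\chi_q(M)=\sum_m\dim(M_m)\,m$.
\end{defn}

The next two lemmas are standard; compare \cite{MY,MZ}.

\begin{lem}\label{lem:local}
Let $M$ be an $\ell$-weight module. On each finite-dimensional $U^0$-stable subspace, $\psi_i^\pm(z)$ are the expansions of one rational function $\psi_i(z)$. There are operators $x_k^\pm[f]:M_m\to M_{mA_k^{\pm1}}$, linear in $f\in\C[[\zeta]]$, such that
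$$x_{i,n}^\pm=\sum_{i(k)=i}x^\pm_k[z_k^ne^{n\zeta}]\,.$$
On any given vector this sum is finite, and $x_k^\pm[f]$ vanishes if $f$ has high enough order. With $\Psi_k(\zeta)=\psi_i(z_ke^\zeta)/(q^{d_i}-q^{-d_i})$, where $i=i(k)$, we have
\begin{align}
\Psi_k(\zeta)\,x_l^\pm[f]&=x_l^\pm[f\,G_{kl}(\zeta,\cdot)^{\pm1}]\,\Psi_k(\zeta)\,,\label{eq:loc1}\\
[x_k^+[f],x_l^-[g]]&=\delta_{kl}\res_{\zeta=0}f(\zeta)g(\zeta)\Psi_k(\zeta)\,.\label{eq:loc2}
\end{align}
Here $G_{kl}(\zeta,\zeta')=(q^Bz_ke^\zeta-z_le^{\zeta'})/(z_ke^\zeta-q^Bz_le^{\zeta'})$, with $B=B_{i(k)i(l)}$, and $G_{kl}^{\pm1}$ is expanded in powers of $\zeta'$.
\end{lem}
\begin{proof}
Let $E$ and $E'\supseteq x^\pm_{i,0}E$ be finite-dimensional and $U^0$-stable. By \eqref{eq:px}, commutators with suitable elements of $U^0$ shift the index of $x^\pm_{i,n}$ by $1$ and by $-1$. So all the $x^\pm_{i,n}|_E$ lie in $\mathrm{Hom}(E,E')$ and satisfy a linear recurrence. Hence $x_i^\pm(z)|_E$ is a finite sum of derivatives of delta functions. By \eqref{eq:px}, the part supported at $z'$ multiplies the $j$-th entry of an $\ell$-weight by $((q^{B_{ij}}z-z')/(z-q^{B_{ij}}z'))^{\pm1}$. The result is a monomial, so $z'=z_k$ for some $k$. By \eqref{eq:pm}, $\psi_i^+-\psi_i^-$ is also a finite sum of derivatives of delta functions on $E$, which gives rationality. Relations \eqref{eq:loc1} and \eqref{eq:loc2} are obtained by separating the supports in \eqref{eq:px} and \eqref{eq:pm}.
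\end{proof}

\begin{lem}\label{lem:Lm}
For every monomial $m$, the simple highest weight module $L(m)$ of highest $\ell$-weight $m$ is an $\ell$-weight module with finite-dimensional $\ell$-weight spaces.
\end{lem}
\begin{proof}
The module exists by the triangular decomposition \cite{H1}, and it is graded by the root lattice. We show by induction on the depth that each graded piece $E$ is finite-dimensional, that $\psi_i$ is rational on $E$ with poles among the $z_k$, $i(k)=i$, and that $x_i^-(z)|_E$ is killed by a polynomial with roots among these $z_k$. Suppose the first two properties hold for $E$ and all three hold for higher pieces. By \eqref{eq:pm}, there is such a polynomial $\Pi$ for which every $x_j^+(z')$ kills $\Pi(z)x_i^-(z)E$. So $\Pi(z)x_i^-(z)E=0$. By \eqref{eq:px}, the first two properties then hold one step lower, and the $\ell$-weights there are monomials.
\end{proof}

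\begin{lem}\label{lem:strings}
Let $M$ be weight-finite. There is $N\geq1$ such that every $\ell$-weight $m$ of $M$ has the following properties.
\begin{enumerate}[i.]
\item $\sum_k|u_k(m)|\leq N|I|$ and $\lev(m)=0$.
\item If $u_k(m)<0$, then $mA_l$ is an $\ell$-weight for some $l$ with $l^+\leq k$ and $p(l)\geq p(k)-2dN$.
\item If $u_k(m)>0$, then $mA_l^{-1}$ is an $\ell$-weight for some $l\geq k$ with $p(l^+)\leq p(k)+2dN$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $N$ so that the eigenvalues of each $\psi^+_{i,0}$ are $q^{nd_i}$ with $|n|\leq N$. By lemma \ref{lem:local} and the triangular decomposition, every vector generates a finite-dimensional $U_i$-module. Its composition factors are tensor products of evaluation modules whose highest weights have sum at most $N$ \cite{CP}. If $k_0,k_1,\dots,k_n$ are consecutive positions of one colour, the $\ell$-weights of the corresponding evaluation module are
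$$Y_{k_0}\cdots Y_{k_{j-1}}\,Y_{k_{j+1}}^{-1}\cdots Y_{k_n}^{-1}\,,\qquad 0\leq j\leq n\,.$$
This gives the bound in i. Changing $j$ by one in a factor that contains $Y_k^{-1}$, or $Y_k$, gives ii and iii. Finally, the weights of $M$ form a finite set that is stable under the affine Weyl group, so they have level zero.
\end{proof}

\section{The regular part of the dual canonical basis}\label{sec:can}
Let $\tilde{\mathfrak g}$ be the affine Lie algebra with diagram $J$. We write $\alpha_\iota$, $h_\iota$, $\varpi_\iota$ and $s_\iota$ for its simple roots, coroots, fundamental weights and reflections, and $\delta$ for its null root. In these and similar symbols, a position $k$ used as a subscript stands for its colour $\iota(k)$.

\subsection{The defect}
Since $D(\lambda_m+\rho_m)=0$, the elements
$$\gamma_a(m)=\sum_{\iota\in J}(\lambda_m+\rho_m)(a_\iota)\,\alpha_\iota$$
satisfy $\gamma_{a+1}(m)=s_a\gamma_a(m)$. Moreover $\gamma_a(Y_a^{-1})=\alpha_a$. Hence $\beta_k=\gamma_0(Y_k^{-1})$ is
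$$\beta_k=s_0\cdots s_{k-1}\alpha_k\quad(k\geq0)\,,\qquad\beta_k=-s_{-1}\cdots s_{k+1}\alpha_k\quad(k<0)\,.$$
The homomorphism $\gamma_0$ is onto the root lattice, and its kernel is generated by the $A_k$. So there is a unique linear form $\partial$, the \emph{defect}, such that $\partial(\gamma_0(m))=-\lev(m)$. It satisfies $\partial(\beta_k)=\nu_{i(k)}>0$.

\begin{lem}\label{lem:roots}
Every product $s_a\cdots s_c$ is reduced. The $\beta_k$ with $k\geq0$ are the positive roots of positive defect, and the $-\beta_k$ with $k<0$ are the positive roots of negative defect. Some power of $s_0\cdots s_{P-1}$ is $\gamma\mapsto\gamma+\kappa\,\partial(\gamma)\delta$ with $\kappa>0$, and $\partial(\delta)=0$.
\end{lem}
\begin{proof}
If $s_0\cdots s_k$ were the first non-reduced product, then $\beta_k=-\beta_l$ for some $0\leq l<k$. This contradicts the positivity of $\partial$. By periodicity, all the products are reduced.

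Some power of $w=s_0\cdots s_{P-1}$ is a translation $\gamma\mapsto\gamma+\theta(\gamma)\delta$, with $\theta(\delta)=0$. Reading off the inversions of its positive and negative powers gives the statement on roots, with $\theta$ in place of $\partial$. It remains to prove that $\theta$ and $\partial$ are proportional.

Identify the root lattice with $\ker D$ as above. The shift $p\mapsto p+2$ defines an automorphism $\tau$ of it that fixes $\delta$ and $\partial$, and $\tau^d=w^{\pm1}$. Hence $\tau$ fixes $\theta$. A $\tau$-invariant element of $\ker D$ is a null vector of $(C_{ij})$, or of the Cartan matrix of $J$ in type $A_{2n}$. So the fixed space of $\tau$ is a line, and the same holds in the dual space.
\end{proof}

\begin{rem}\label{rem:table}
The roots of defect zero are those of the loop algebra of a Levi subalgebra $\mathfrak l$. The values $\partial(\beta_k)=\nu_{i(k)}$ give the following types; the last column is not used in the proofs. For simply laced $\mathfrak g$ these are the regular roots of a tame quiver \cite{DR}.
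\begin{center}
\begin{tabular}{|c|c|c|}
\hline
$\mathfrak g$&$J$&$\mathfrak l$\\ \hline
$A_{2n-1}$&$A_{2n-1}^{(1)}$&$A_{n-1}\times A_{n-1}$\\
$A_{2n}$&$A_{4n+1}^{(1)}$&$A_{2n}\times A_{2n}$\\
$B_n$&$D_{2n}^{(1)}$&$A_3\times A_{2n-4}$\\
$C_n$&$D_{n+2}^{(1)}$&$A_{n+1}$\\
$D_n$&$D_n^{(1)}$&$A_1\times A_1\times A_{n-3}$\\
$E_n$&$E_n^{(1)}$&$A_1\times A_2\times A_{n-4}$\\
$F_4$&$E_7^{(1)}$&$A_2\times A_4$\\
$G_2$&$E_6^{(1)}$&$A_1\times A_4$\\ \hline
\end{tabular}
\end{center}
\end{rem}

\subsection{Recollections}
Let $\fn\subset\tilde{\mathfrak g}$ be generated by the Chevalley generators $F_\iota$, and give $F_\iota$ degree $\alpha_\iota$. Let $\Ns$ be its pro-unipotent group, so that $\C[\Ns]$ is the graded dual of $U(\fn)$. Let $(\phi_b)_{b\in\B}$ be the dual canonical basis of $\C[\Ns]$. Its structure constants are non-negative integers \cite{Lu1}. We use four further results.

\smallskip\noindent\textbf{(B1)} \cite{Ka1}. The degree in $t$ of $\phi_b(e^{tF_\iota}\,\cdot)$ is $\varepsilon_\iota(b)$, and its leading coefficient is $\phi_{\tilde e_\iota^{\max}b}$. The same holds on the right with $\varepsilon^*_\iota$ and $\tilde e_\iota^*$.

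\smallskip\noindent\textbf{(B2)} \cite{Ka2,NZ}. For finitely supported $\xi\in\Z^{[a,\infty)}$, put
$$\sigma_k(\xi)=\xi_k+\sum_{l>k}\langle h_k,\alpha_l\rangle\xi_l\,,\qquad\varepsilon^*_\iota(\xi)=\max_{k\geq a,\ \iota(k)=\iota}\sigma_k(\xi)\geq0\,.$$
Let $\tilde f^*_\iota$ add $1$ to $\xi_k$ for the first $k$ realizing this maximum. The \emph{left string datum} $\xi^a(b)$ has coordinates $\varepsilon_a(b)$, $\varepsilon_{a+1}(\tilde e_a^{\max}b)$, and so on. The map $\xi^a$ is injective and respects $\varepsilon^*_\iota$ and $\tilde f_\iota^*$. Its image is generated from $0$ by the $\tilde f^*_\iota$.

Symmetrically, $b$ has a \emph{right string datum} $\bn\in\N^{(-\infty,c]}$. Then $\varepsilon_\iota(b)$ is the maximum, over $k$ of colour $\iota$, of
$$\sigma'_k(\bn)=n_k+\sum_{l<k}\langle h_k,\alpha_l\rangle n_l\,,$$
and $\tilde f_\iota$ adds $1$ to $n_k$ for the last $k$ realizing it.

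\smallskip\noindent\textbf{(B3)} \cite{Sa,Lu2}. Saito's reflection $S_\iota b=(\tilde f^*_\iota)^{\varphi_\iota(b)}\tilde e_\iota^{\max}b$ is a bijection from $\{\varepsilon^*_\iota=0\}$ to $\{\varepsilon_\iota=0\}$, and it acts on degrees by $s_\iota$. Let $\fn^\iota$ be the sum of the root spaces of $\fn$ other than $\C F_\iota$. The automorphism of $\fn^\iota$ induced by $s_\iota$ carries $\phi_b|_{U(\fn^\iota)}$ to $\pm\phi_{S_\iota b}|_{U(\fn^\iota)}$.

\smallskip\noindent\textbf{(B4)} \cite{BZ,KO,O}. Fix $a\leq c$ and $w=s_a\cdots s_c$. Put $\phi(t)=\phi(e^{t_aF_a}\cdots e^{t_cF_c})$. This embeds the coordinate ring of the unipotent cell $\Ns^w$ in $\C[t_a^{\pm1},\dots,t_c^{\pm1}]$. For $k\in[a,c]$, let $\Delta_k$ be the generalized minor between the extremal weights $s_a\cdots s_k\varpi_k$ and $\varpi_k$. Its left string datum $\be^{(k)}$ has coordinates $\langle h_l,s_{l+1}\cdots s_k\varpi_k\rangle$ for $l\leq k$, and $0$ for $l>k$. If $k^+>c$, then $\Delta_k(t)=t^{\be^{(k)}}$, and we call $\Delta_k$ \emph{frozen}.

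The non-zero $\phi_b(t)$, divided by monomials in the frozen minors, form a basis of $\C[\Ns^w]$. There is an algebra automorphism $\eta$ of $\C[\Ns^w]$ that permutes this basis \cite[Theorem 6.1]{KO} and satisfies $\eta(\Delta_k)=t^{-\be^{(k)}}$ for all $k\in[a,c]$ \cite{O}. It is the inverse of the twist automorphism.

\smallskip
Repeated application of $\tilde f^*_a$ to $\xi\in\Z^{[a,\infty)}$ eventually changes only $\xi_a$. We write $\xi^\sharp$ for the eventual restriction to $[a+1,\infty)$. If $\xi=\xi^a(b)$ and $\varepsilon_a^*(b)=0$, then exactly $-\sigma_a(\xi)=\varphi_a(b)$ applications act beyond $a$. Hence
\begin{equation}\label{eq:saito}
\xi^a(b)^\sharp=\xi^{a+1}(S_ab)\qquad\text{if }\varepsilon^*_a(b)=0\,.
\end{equation}

\subsection{Regular elements}
\begin{defn}
An element $b\in\B$ is \emph{regular} if there is a sequence $(b_a)_{a\in\Z}$ with $b_0=b$, $\varepsilon^*_a(b_a)=0$ and $b_{a+1}=S_ab_a$ for all $a$. The sequence is then unique. We decompose $\fn=\fn_<\oplus\fn^\reg\oplus\fn_>$ according to the sign of the defect, and let $\Ns^\reg\subset\Ns$ be the group of $\fn^\reg$.
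\end{defn}

\begin{prop}\label{prop:reg}
The $\phi_b$ with $b$ regular span a subalgebra of $\C[\Ns]$, and their restrictions form a basis of $\C[\Ns^\reg]$. If $b$ is regular, its degree has defect zero and $b_{nP}=b$ for some $n>0$.
\end{prop}
\begin{proof}
For a reduced word $w=s_{\iota_1}\cdots s_{\iota_n}$, let $\fn(w)$ be the span of the root spaces of its inversions. We claim that $\phi$ vanishes on $U(\fn)\fn(w)$ if and only if it is a combination of the $\phi_b$ for which $S_{\iota_n}\cdots S_{\iota_1}b$ is defined.

Put $\iota=\iota_1$ and $w=s_\iota w'$. By (B1), the functions vanishing on $U(\fn)F_\iota$ are spanned by the $\phi_b$ with $\varepsilon_\iota^*(b)=0$. Let $\phi$ be one of them. Let $\phi'$ be the function vanishing on $F_\iota U(\fn)$ that corresponds to $\phi$ under $s_\iota$ as in (B3). By the PBW theorem,
$$U(\fn)\fn(w)=U(\fn^\iota)\,s_\iota\fn(w')+U(\fn)F_\iota\,,\qquad U(\fn)\fn(w')\subseteq U(\fn^\iota)\fn(w')+F_\iota U(\fn)\,.$$
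So $\phi$ vanishes on $U(\fn)\fn(w)$ if and only if $\phi'$ vanishes on $U(\fn)\fn(w')$. The claim follows from (B3) by induction.

By the claim, its mirror image and lemma \ref{lem:roots}, the regular $\phi_b$ span the annihilator of $\fn_<U(\fn)+U(\fn)\fn_>$. This is the algebra of functions invariant under $\fn_<$ on the left and under $\fn_>$ on the right. By the PBW theorem, it restricts isomorphically onto $\C[\Ns^\reg]$.

Let $b$ be regular of degree $\gamma$. By lemma \ref{lem:roots}, $\gamma+j\kappa\,\partial(\gamma)\delta$ is the degree of some $b_a$ for every $j\in\Z$. So $\partial(\gamma)=0$. Hence, for some $n>0$, the injective map $b\mapsto b_{nP}$ preserves the finite set of regular elements of degree $\gamma$. Some power of it is the identity.
\end{proof}

\subsection{The main theorem}
For a series $\chi$ in the $Y_k^{\pm1}$, let $\chi_{[a,c]}$ be the sum of its terms supported in $[a,c]$.

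\begin{thm}\label{thm:main}
The following hold.
\begin{enumerate}[i.]
\item For each regular $b$, there is a simple weight-finite module $M(b)$, with finite-dimensional $\ell$-weight spaces, that has the following property. For all large $c$, $\chi_q(M(b))_{[0,c]}$ is the Laurent polynomial expressing the restriction of $\phi_b$ to $\Ns^{s_0\cdots s_c}$ in the coordinates
$$Y_k=\Delta_{k^-}/\Delta_k\,,\qquad k\in[0,c]\,,$$
where $\Delta_l=1$ for $l<0$. The series $\chi_q(M(b))$ is invariant under a shift $Y_k\mapsto Y_{k+nP}$ with $n>0$, so these polynomials determine it.
\item Every simple object of $\WF$ is isomorphic to exactly one $M(b)$.
\item The map $\chi_q$ is injective on $K_0(\WF)$, and its image is closed under multiplication. For the resulting product, $[M(b)]\mapsto\phi_b|_{\Ns^\reg}$ is a ring isomorphism
$$\C\otimes K_0(\WF)\stackrel{\sim}{\longrightarrow}\C[\Ns^\reg]\,.$$
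\end{enumerate}
In particular, the structure constants of $K_0(\WF)$ are those of the dual canonical basis. The complexified ring is a polynomial ring, with one generator for each positive real root of defect zero and $|J|-1$ generators for each positive multiple of $\delta$.
\end{thm}
The proof occupies the rest of the paper.

\begin{rem}
Let $\mathfrak g$ be of type $A_3$, with $i\equiv p\bmod2$ at all positions. In this remark we index by nodes and by pairs $(i,p)$. Let $\phi_b$ have degree $\alpha_0+\alpha_1$, with value $1$ on $F_0F_1$ and $0$ on $F_1F_0$. Then $M(b)$ is the vector representation, with $q$-character $\sum_{p\in\Z}Y_{p+2,p}Y_{p+1,p+1}^{-1}$. For the word $(0,2,1,3,0,2)$, the formula of part i reads
$$\phi_b=\frac{\Delta_{1,1}}{\Delta_{2,0}}+\frac{\Delta_{2,2}}{\Delta_{2,0}\Delta_{3,1}}\,.$$
\end{rem}

\section{Truncated modules}\label{sec:trunc}
\subsection{$\Omega$-modules}
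\begin{defn}
Let $\Omega\subseteq\Z$. An \emph{$\Omega$-module} is a vector space $V$ graded by the free abelian group on $\Omega$, up to an overall shift. For each $k\in\Omega$, it carries operators $x_k^\pm[f]$ that change the $k$-th degree by $\pm1$, and a series $\Psi_k(\zeta)$ of degree zero. These satisfy \eqref{eq:loc1} and \eqref{eq:loc2}. The coefficients of the $\Psi_k$ commute and act locally finitely. For $v\in V$, we require that $\Psi_k(\zeta)v\in V((\zeta))$ and that $x^\pm_k[f]v=0$ for $f$ of high order. Submodules are graded.
\end{defn}
Consider an $\ell$-weight module whose $\ell$-weights are congruent modulo the $A_k$. By lemma \ref{lem:local}, it is an $\Omega$-module for $\Omega=\Z$, with the same submodules.

\begin{lem}\label{lem:omega}
Let $V$ be a simple $\Omega$-module.
\begin{enumerate}[i.]
\item If $V$ has a maximal degree, then that component is a line and it generates $V$ under the $x_k^-$. The eigenvalues $\kappa_k(\zeta)$ of the $\Psi_k(\zeta)$ on this line determine $V$ up to isomorphism. The graded dimension of $V$ depends only on the orders of the $\kappa_k$.
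\item Let $\Omega'\subseteq\Omega$, and let $V'$ be the part of $V$ with prescribed degrees outside $\Omega'$. Suppose that all the $x_k^-$ with $k\notin\Omega'$ kill $V'$, or that all the $x^+_k$ with $k\notin\Omega'$ do. Then $V'$ is zero or a simple $\Omega'$-module.
\item Let $W$ be a graded subspace stable under all the $\Psi_l$ and $x_l^-$. Suppose that the $k$-th degree is constant on $W$ and that $\Psi_k$ has no pole on $W$. Then $x_k^+W=0$. The same holds with the signs exchanged.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:loc1} and \eqref{eq:loc2}, a submodule is generated by applying first the $x^+$, then the $\Psi$, then the $x^-$, or in the opposite order. This gives ii. Applied to a common eigenvector of maximal degree, it gives the first assertion of i. If two such modules have the same $\kappa_k$, the sum of their top vectors generates the graph of an isomorphism. For units $u_k\in\C[[\zeta]]$, replacing $\Psi_k$ by $u_k\Psi_k$ and $x_k^+[f]$ by $x_k^+[u_kf]$ preserves the relations. This completes i.

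In iii, the span of $x_k^+W$ is stable under the $\Psi_l$ and the $x_l^-$ with $l\neq k$. It is killed by $x_k^-$, by \eqref{eq:loc2}. So the submodule it generates has $k$-th degree larger than that of $W$. Since $V$ is simple, this submodule is zero.
\end{proof}

Let $m$ be supported in $[a,c]$, where $c=\infty$ is allowed, and put $\Omega=\{k:a\leq k,\ k^+\leq c\}$. Let $V_{[a,c]}(m)$ be the sum of the $\ell$-weight spaces of $L(m)$ whose $\ell$-weights differ from $m$ by $A_k$'s with $k\in\Omega$. It is a simple $\Omega$-module by lemma \ref{lem:omega}.ii. We denote its $q$-character by $X_{[a,c]}(m)$. By lemma \ref{lem:omega}.i, $X_{[a,c]}(m)/m$ depends only on the $\ord_k(m)$ with $k\in\Omega$.

\subsection{String coordinates}
For $m$ supported in $[a,\infty)$, put $\xi_k(m)=\rho_m(k^-)-\rho_m(k)$ for $k\geq a$. The equation $D\rho_m=-u(m)$ becomes
\begin{equation}\label{eq:usigma}
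u_k(m)=-\sigma_k(\xi(m))\,,\qquad\text{and}\qquad\gamma_a(m)=\sum_{k\geq a}\xi_k(m)\alpha_k\,.
\end{equation}
This system is triangular. So $m\mapsto t^{-\xi(m)}$ identifies the monomials supported in $[a,c]$ with the Laurent monomials in $t_a,\dots,t_c$. Since $\sigma_l(\be^{(k)})=\langle h_l,\varpi_k\rangle$ for $l\leq k$, we get
\begin{equation}\label{eq:dict}
A_k^{-1}=t_k/t_{k^+}\,,\qquad t^{-\be^{(k)}}=\prod_{a\leq l\leq k,\ \iota(l)=\iota(k)}Y_l^{-1}\,.
\end{equation}
For $m=t^{\bn}$, equation \eqref{eq:usigma} reads $u_k(m)=-\sigma'_k(\bn)-\langle h_k,\gamma_a(m)\rangle$. Hence
\begin{equation}\label{eq:ord}
\ord_k(t^\bn)=\sigma'_k(\bn)-\sigma'_{k^+}(\bn)=-n_k-n_{k^+}+\sum_{k<l<k^+,\ \iota(l)\sim\iota(k)}n_l\,.
\end{equation}
By \eqref{eq:dict}, the frozen minors $t^{\be^{(k)}}$ have order zero on $\Omega$. Multiplying $m$ by a monomial in them therefore multiplies $X_{[a,c]}(m)$ by the same monomial.

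Finally, let $m^\sharp$ be the monomial supported in $[a+1,\infty)$ with $\xi(m^\sharp)=\xi(m)^\sharp$. The induction in the next proof is the crystal argument behind the description of localized dual canonical bases by cellular crystals \cite{KN}.

\begin{prop}\label{prop:top}
\begin{enumerate}[i.]
\item For $c<\infty$, the $X_{[a,c]}(m)$ are exactly the elements of the basis of $\C[\Ns^w]$ in \textup{(B4)}. In particular, $V_{[a,c]}(m)$ is finite-dimensional.
\item Put $\varepsilon=\varepsilon_a^*(\xi(m))$. The smallest exponent of $Y_a$ in $X_{[a,\infty)}(m)$ is $-\varepsilon$. The corresponding part of $V_{[a,\infty)}(m)$ is a simple $[a+1,\infty)$-module with highest $\ell$-weight $Y_a^{-\varepsilon}m^\sharp$.
\end{enumerate}
\end{prop}
\begin{proof}
By lemma \ref{lem:KLR}, every element of the basis is an $X_{[a,c]}(m)$. For the converse, let $\be$ be the sum of the $\be^{(k)}$ with $k^+>c$. Its coordinates are positive because the word is reduced. By \eqref{eq:ord}, $\sigma'_k(\be)$ depends only on $\iota(k)$. We show by induction on $c-a$ that, for any $\bn\in\Z^{[a,c]}$ and all large $j$, the vector $\bn+j\be$ is a right string datum.

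Define $\tilde e$ on $\Z^{[a,c]}$ by subtracting $1$ from $n_k$, where $k$ is the first position of colour $\iota(a)$ in $[a,c]$ that maximizes $\sigma'_k$. Its inverse $\tilde f$ adds $1$ at the last such position. On vectors with $n_a\geq0$, $\tilde f$ is the operator $\tilde f_a$ of (B2). The operator $\tilde e$ commutes with translation by $\be$ and lowers the maximum by one. After finitely many steps it acts only at $a$. Let $\bn'$ be the eventual restriction of $\bn$ to $[a+1,c]$.

For large $j$, let $E$ be the maximum for $\bn+j\be$. Then $\tilde e^E(\bn+j\be)$ has coordinate $0$ at $a$ and restriction $\bn'+j\be|_{[a+1,c]}$. By induction, it is the right string datum of some $b'$, and $\varepsilon_a(b')=0$. So $\bn+j\be$ is the right string datum of $b=\tilde f_a^Eb'$. By lemma \ref{lem:KLR}, $X_{[a,c]}(t^\bn)=t^{-j\be}\phi_b(t)$. This proves i.

By (B1), $\phi_b(t)$ has degree $E$ in $t_a$, with leading coefficient $\phi_{b'}(t)$. So $X_{[a,c]}(t^{\bn})$ has degree $\max_k\sigma'_k(\bn)$ in $t_a$, with leading coefficient $X_{[a+1,c]}(t^{\bn'})$. Now let $m=t^\bn$ and let $c$ be large. The function $\sigma_k(-\bn)-\sigma_k'(\bn)=\langle h_k,\gamma_a(m)\rangle$ is constant on a colour. So $\tilde e$ acts on $\bn$ as $\tilde f_a^*$ acts on $\xi(m)=-\bn$, and $-\bn'=\xi(m)^\sharp$. In any term, the exponent of $Y_a$ is $-\langle h_a,\gamma_a(m)\rangle$ minus the exponent of $t_a$. Its smallest value is therefore $-\varepsilon$. Letting $c$ grow and using lemma \ref{lem:omega}.ii proves ii.
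\end{proof}

\begin{prop}\label{prop:twist}
Suppose that $m$ is supported in $[a,c]$ and $\xi(m)=\xi^a(b)$. Then $X_{[a,c]}(m)$ is the Laurent polynomial expressing $\phi_b|_{\Ns^w}$ in the coordinates $Y_k=\Delta_{k^-}/\Delta_k$, where $\Delta_l=1$ for $l<a$.
\end{prop}
\begin{proof}
Order the monomials in $t$ lexicographically, starting with $t_a$. By (B1), the largest monomial of $\phi_b(t)$ is $t^{\xi^a(b)}$, and that of $\Delta_k(t)$ is $t^{\be^{(k)}}$. The $\be^{(k)}$ form a basis of $\Z^{[a,c]}$, so we can write $\eta(\phi_b)=\sum_{\mathbf g}c_{\mathbf g}\,t^{-\sum_kg_k\be^{(k)}}$. Applying $\eta^{-1}$ gives
$$\phi_b=\sum_{\mathbf g}c_{\mathbf g}\prod_k\Delta_k^{g_k}\qquad\text{on }\Ns^w\,.$$
By \eqref{eq:dict}, $\eta(\phi_b)$ is thus the Laurent polynomial in the statement. Comparing largest monomials shows that the largest $\sum_kg_k\be^{(k)}$ that occurs is $\xi^a(b)$. So the smallest monomial of $\eta(\phi_b)$ is $t^{-\xi^a(b)}=m$.

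By (B4) and proposition \ref{prop:top}.i, $\eta(\phi_b)=X_{[a,c]}(m')$ for some $m'$. By \eqref{eq:dict}, its smallest monomial is $m'$. Hence $m'=m$.
\end{proof}

\section{Simple weight-finite modules}\label{sec:struct}
In this section, $M$ is a simple weight-finite module. Its $\ell$-weights are congruent modulo the $A_k$. Let $N$ be as in lemma \ref{lem:strings}, and put $R_0=2dN$ and $R=1+R_0N|I|\max_i\nu_i$.

\begin{prop}\label{prop:bounds}
Let $m$ be an $\ell$-weight of $M$.
\begin{enumerate}[i.]
\item If $m$ is supported in $\{k:p(k)>p(a)+R\}$, there is an $\ell$-weight $m^+\geq m$ supported in $\{k\geq a:p(k)\leq p(a)+R\}$.
\item If $m$ is supported in $\{k:p(k)<p(c)-R\}$, there is an $\ell$-weight $m^-\leq m$ supported in $\{k\leq c:p(k)\geq p(c)-R\}$.
\item $\lambda_m\geq0$ and $\rho_m\geq0$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $c$ so that $m$ is supported in $[a,c]$. By lemma \ref{lem:strings}.i, only finitely many $\ell$-weights are supported in $[a,c]$. Let $m^+$ be maximal among those that are $\geq m$, and put $u_k=u_k(m^+)$. By lemma \ref{lem:strings}.ii, $u_k\geq0$ whenever $p(k)>p(a)+R_0$.

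Put $T=p(a)+R$ and define the homomorphism
$$\pi(m')=\sum_ku_k(m')\,\nu_{i(k)}\max(T-p(k),0)\,.$$
The monomial $A_l$ has level zero. The values of $p$ at its negative factors lie between $p(l)$ and $p(l^+)$, symmetrically about the midpoint. By convexity, $\pi(A_l)\geq0$. So $\pi(m^+)\geq\pi(m)=0$.

Suppose that $u_k\neq0$ for some $k$ with $p(k)>T$. All such exponents are positive and $\lev(m^+)=0$, so $\sum_{p(k)\leq T}u_k\nu_{i(k)}\leq-1$. Therefore
$$\pi(m^+)=R\sum_{p(k)\leq T}u_k\nu_{i(k)}-\sum_{p(k)\leq T}u_k\nu_{i(k)}\,(p(k)-p(a))\leq-R+R_0N|I|\max_i\nu_i<0\,.$$
This contradiction proves i. Part ii is its mirror image, using lemma \ref{lem:strings}.iii.

Finally, $\rho_m\geq\rho_{m^+}$, and $\rho_{m^+}(k)=0$ when $p(k)>p(a)+R$. Letting $a\to-\infty$ gives $\rho_m\geq0$. In the same way, ii gives $\lambda_m\geq0$.
\end{proof}

Let $M_{\geq a}$ be the sum of the $M_m$ with $m$ supported in $[a,\infty)$. For regular $b$, let $m_a(b)$ be the monomial supported in $[a,\infty)$ with $\xi(m_a(b))=\xi^a(b_a)$.

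\begin{prop}\label{prop:direct}
There is a unique regular $b$ such that $M_{\geq a}\cong V_{[a,\infty)}(m_a(b))$ for all $a$. It determines $M$ up to isomorphism.
\end{prop}
\begin{proof}
By proposition \ref{prop:bounds}.ii, $M_{\geq a}\neq0$. By \eqref{eq:supp} and $\lambda_m\geq0$, the $x_k^-$ with $k<a$ kill $M_{\geq a}$. So it is a simple $[a,\infty)$-module, by lemma \ref{lem:omega}.ii. Since $\rho_m\geq0$, it has a maximal $\ell$-weight $m_a$. Hence $M_{\geq a}\cong V_{[a,\infty)}(m_a)$.

Apply proposition \ref{prop:bounds}.i to an $\ell$-weight supported far to the right. Then $m_a\geq m^+$, so $0\leq\rho_{m_a}\leq\rho_{m^+}$. By \eqref{eq:supp}, $m_a$ and $\xi(m_a)$ are supported in $\{k:p(k)\leq p(a)+R\}$.

The exponent of $Y_a$ in an $\ell$-weight $m$ of $M_{\geq a}$ is $\lambda_m(a)\geq0$. It vanishes exactly on $M_{\geq a+1}\neq0$. So proposition \ref{prop:top}.ii gives
\begin{equation}\label{eq:dyn}
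\varepsilon_a^*(\xi(m_a))=0\,,\qquad\xi(m_{a+1})=\xi(m_a)^\sharp\,.
\end{equation}
Fix $c$. The function $\sigma_k(\xi)$ only involves coordinates $\geq k$. So an operator $\tilde f^*_\iota$ either leaves the restriction of $\xi$ to $[c,\infty)$ unchanged, or acts on it as $\tilde f_\iota^*$. By \eqref{eq:dyn}, $\xi(m_c)$ is therefore obtained by operators $\tilde f^*_\iota$ from the restriction of $\xi(m_a)$, for any $a<c$. That restriction is zero when $p(a)+R<p(c)$. By (B2), $\xi(m_c)=\xi^c(b_c)$ for a unique $b_c\in\B$. By \eqref{eq:dyn} and \eqref{eq:saito}, $b=b_0$ is regular, with sequence $(b_c)$.

Suppose that $M'$ gives the same $b$. The isomorphisms $M_{\geq a}\to M'_{\geq a}$ are unique up to scalars. Normalize them, for $a\leq0$, on the top line of $M_{\geq0}$. They then glue to an isomorphism that commutes with all the $\Psi_k$ and $x_k^\pm$, hence with $U$.
\end{proof}

\section{Construction of the modules and the Grothendieck ring}\label{sec:constr}
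\subsection{The module $M(b)$}
Let $b$ be regular. Put $m_a=m_a(b)$ and $V_a=V_{[a,\infty)}(m_a)$. By proposition \ref{prop:top}.ii and \eqref{eq:saito}, the smallest exponent of $Y_a$ in $V_a$ is $0$, and the corresponding part is isomorphic to $V_{a+1}$. A rational function is determined by any of its Laurent expansions, so this isomorphism commutes with the $\psi_i(z)$. Using these embeddings, put
$$M=M(b)=\bigcup_{a\in\Z}V_a\,.$$
This is a simple $\Omega$-module for $\Omega=\Z$, and $M_{\geq a}=V_a$. The $x_k^-$ with $k<a$ kill $M_{\geq a}$.

Every $\ell$-weight $m$ of $M$ satisfies $m\leq m_a$ for $a\ll0$. String data are non-negative, so $\rho_{m_a}(k)\geq0$ for $k\geq a$. Hence $\rho_m\geq0$. Define $M_{\leq c}$ in the same way as $M_{\geq a}$. By \eqref{eq:supp}, the $x_k^+$ with $k^+>c$ kill $M_{\leq c}$. The space $M_{\geq a}\cap M_{\leq c}$ is zero or equal to $V_{[a,c]}(m_a)$, so it is finite-dimensional.

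\begin{lem}\label{lem:speed}
Fix $i\in I$. The subspace generated from $M_{\geq a}$ by the $\Psi_l$ and the $x_k^\pm$ with $i(k)=i$ lies in $M_{\geq a-P}$. The subspace generated in the same way from $M_{\leq c}$ lies in $M_{\leq c+P}$. Only finitely many $x_k^\pm$ act non-trivially on a given vector.
\end{lem}
\begin{proof}
The series $G_{kl}^{\pm1}$ has no pole unless $\ord_k(A_l^{\pm1})<0$. So \eqref{eq:loc1} shows that $x_l^\pm$ creates no pole of $\Psi_k$ except in that case.

Let $k^+<a$. The space $M_{\geq a}$ is generated from its top vector by the $x_l^-$ with $l\geq a$, and $\ord_k(m_a)=\ord_k(A_l)=0$. So $\Psi_k$ has no pole on $M_{\geq a}$. Let $W$ be generated from $M_{\geq a}$ by the $x_l^+$ with $i(l)=i$ and $l^+\geq a$. It is stable under all the $\Psi_l$ and $x_l^-$, and it lies in $M_{\geq a-P}$. If $i(k)=i(l)$, then $\ord_k(A_l)<0$ only for $k=l^+$. Hence, if $i(k)=i$ and $k^+<a$, $\Psi_k$ has no pole on $W$. Also $\lambda_m(k)=0$ on $W$. By lemma \ref{lem:omega}.iii, $x_k^+W=0$. This proves the first assertion.

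Let $k>c$. If $M_{\leq c}\neq0$, its vectors are obtained from the top vectors of the $V_a$, $a\ll0$, by the $x_l^-$ with $l^+\leq c$, and these $m_a$ are supported in $(-\infty,c]$. So $\Psi_k$ has no pole on $M_{\leq c}$. Let $W$ be generated from $M_{\leq c}$ by the $x_l^-$ with $i(l)=i$ and $l\leq c$. The same argument with the signs exchanged gives $x_k^-W=0$ if $i(k)=i$. This proves the second assertion.

Altogether, a vector of $M_{\geq a}\cap M_{\leq c}$ is killed by $x_k^\pm$ whenever $k^+<a$ or $k>c$.
\end{proof}

\begin{prop}\label{prop:converse}
$M(b)$ is a simple weight-finite $U$-module.
\end{prop}
\begin{proof}
Define $x^\pm_{i,n}$ by the formula of lemma \ref{lem:local}; the sum is finite by lemma \ref{lem:speed}. Relations \eqref{eq:px}, \eqref{eq:xx} and the Drinfel'd--Serre relations split into components according to the grading by the $A_k$. Each component involves finitely many $x_k^\pm$. It holds on $V_a$ for $a\ll0$, because it holds in $L(m_a)$. The poles of $\psi_i(z)$ are among the $z_k$, so \eqref{eq:pm} follows from \eqref{eq:loc2} by partial fractions. Thus $M$ is a simple $\ell$-weight $U$-module. By lemma \ref{lem:speed}, each $U_i$ acts locally finitely.

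Let $\dot\alpha_i$ and $\dot\delta$ be the simple roots and the null root of $\dot{\mathfrak g}$. Choose a weight $\mu_0$ of $\dot{\mathfrak g}$ that describes the action of the $\psi^+_{i,0}$ on $M_{m_0}$. Give $M_m$ the weight
$$\mu(m)=\mu_0+\sum_k\big(\rho_{m_0}(k)-\rho_m(k)\big)\dot\alpha_{i(k)}\,.$$
By proposition \ref{prop:reg} and \eqref{eq:usigma}, these weights have level zero. The function $\rho_{m_0}$ is bounded, since its values at $k<0$ are coordinates of the degrees of the $b_a$, which are periodic.

If $m$ occurs in $M_{\geq a}$ with $a\leq0$, then $\rho_m(k)=\rho_{m_0}(k)$ for $k<a$, and $\rho_m\geq0$. So the height of $\mu(m)-\mu_0$ is at most $K(1+|a|)$, for a constant $K$ independent of $a$ and $m$.

Let $\mu$ be a weight of $M_{\geq a}$. By lemma \ref{lem:speed} and $\mathfrak{sl}_2$-theory, each simple reflection of $\mu$ is a weight of $M_{\geq a-P}$. A translation of length $L$ in the Weyl group of $\dot{\mathfrak g}$ sends $\mu$ to $\mu+n\dot\delta$, where $n$ is linear in $\mu$. So $\mu+jn\dot\delta$ is a weight of $M_{\geq a-jLP}$ for every $j\in\N$. Letting $j\to\infty$ gives $n\leq KLP$. We apply this to a basis of the translation lattice and to its negative. It follows that the weights of $M$ take finitely many values modulo $\dot\delta$.
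\end{proof}

\subsection{Proof of theorem \ref{thm:main}}
Propositions \ref{prop:direct} and \ref{prop:converse} prove ii. For large $c$, we have $\chi_q(M(b))_{[0,c]}=X_{[0,c]}(m_0(b))$, so proposition \ref{prop:twist} gives the formula in i. If $b_{nP}=b$, then $m_{a+nP}(b)$ is the shift of $m_a(b)$ for all $a$. So $\chi_q(M(b))$ is invariant under that shift. This proves i.

For finitely many distinct $b$ and large $c$, the polynomials $\chi_q(M(b))_{[0,c]}$ have distinct smallest monomials $t^{-\xi^0(b)}$. So $\chi_q$ is injective.

Let $m'$ and $m''$ be $\ell$-weights of $M(b')$ and $M(b'')$. The maps $m\mapsto\lambda_m$ and $m\mapsto\rho_m$ are additive. By proposition \ref{prop:bounds}.iii and \eqref{eq:supp}, $m'm''$ is supported in $[a,c]$ if and only if $m'$ and $m''$ both are. Hence the product $\chi_q(M(b'))\chi_q(M(b''))$ is well defined, and its truncation to $[a,c]$ is the product of the truncations.

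By proposition \ref{prop:reg}, $\phi_{b'}\phi_{b''}=\sum_bc^b_{b'b''}\phi_b$, where the sum is finite and runs over regular elements. By i, the identity
$$\chi_q(M(b'))\,\chi_q(M(b''))=\sum_bc^b_{b'b''}\,\chi_q(M(b))$$
holds after truncation to $[0,c]$, for all large $c$. Both sides are invariant under a common shift, and a power of that shift moves any given monomial into some $[0,c]$. So the identity holds without truncation. With proposition \ref{prop:reg}, this proves iii. Finally, $\C[\Ns^\reg]$ is the symmetric algebra of the graded dual of $\fn^\reg$, which gives the last assertion.\qed

\appendix
\section{A lemma about quiver Hecke modules}
The following lemma adapts the method of \cite{KTWWY,VV3} to $\Omega$-modules.

\begin{lem}\label{lem:KLR}
Let $a\leq c$, and let $b\in\B$ have right string datum $\bn$ on $(-\infty,c]$. If $\bn$ is supported in $[a,c]$, then $\phi_b(t)=X_{[a,c]}(t^\bn)$. Otherwise $\phi_b(t)=0$.
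\end{lem}
\begin{proof}
\emph{Step 1: difference operators.} Let $\gamma$ be the degree of $b$. A \emph{configuration} is an $\bn\in\N^\Z$ with $\sum_kn_k\alpha_k=\gamma$. We view it as $n_k$ particles at each position $k$. A particle $s$ at position $k$ has a node $i(s)=i(k)$, a formal variable $y_s$, and a coordinate $\theta_s=p(k)\hbar+y_s$. Let $\mathcal P_\bn$ be the ring of power series in the $y_s$ that are symmetric in the particles at each position.

For $j\neq i$, let $Q_{ji}(x)=\prod_n\sh(x+n\hbar)$, where $n$ runs from $B_{ij}+d_j$ to $-B_{ij}-d_j$ in steps of $2d_j$. Then
\begin{equation}\label{eq:Q}
\frac{Q_{ji}(x-d_j\hbar)}{Q_{ji}(x+d_j\hbar)}=\frac{\sh(x+B_{ij}\hbar)}{\sh(x-B_{ij}\hbar)}\,.
\end{equation}
Fix a total order on $I$. For $i=i(k)$ and $x=(p(k)+d_i)\hbar+\zeta$, define operators on $\bigoplus_\bn\mathcal P_\bn$ by
\begin{align*}
\Psi_k(\zeta)&=-\sh(2d_i\hbar)\,\frac{\prod_{i(s)\neq i}Q_{i(s)i}(x-\theta_s)}{\prod_{i(s)=i}\sh(x-\theta_s-d_i\hbar)\sh(x-\theta_s+d_i\hbar)}\,,\\
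x_k^\pm[f]\,\Phi&=\sum_sf(y_s)\,\frac{\prod_{s'\in S^\pm}Q_{i(s')i}(\theta_s\mp d_i\hbar-\theta_{s'})}{\prod_{s'\neq s,\ i(s')=i}\sh(\theta_s-\theta_{s'})}\;\Phi\big|_{\theta_s\mapsto\theta_s\mp2d_i\hbar}\,.
\end{align*}
The series $\Psi_k$ is expanded in powers of the $y_s$. The operator $x_k^+$ moves a particle from $k$ to $k^+$, and $x_k^-$ moves one from $k^+$ to $k$. The sum runs over the particles of the new configuration at the arrival position. The set $S^+$ consists of the particles with node smaller than $i$, and $S^-$ of those with node larger than $i$.

Moving a particle $s$ from $l$ to $l^+$ multiplies $\Psi_k(\zeta)$ by $G_{kl}(\zeta,y_s)$. This follows from \eqref{eq:Q} for different nodes, and is immediate for equal nodes. So \eqref{eq:loc1} holds.

In $[x_k^+[f],x_l^-[g]]$, the terms in which two different particles move cancel. For different nodes, this follows from \eqref{eq:Q} applied to $Q_{ij}$ and $Q_{ji}$. For equal nodes, it follows from $\sh(x)\sh(2d_i\hbar-x)=\sh(-x)\sh(x-2d_i\hbar)$. In the remaining terms, $k=l$ and a particle $s$ at $k$ or $k^+$ moves and returns. It contributes the residue of $fg\Psi_k$ at $\zeta=y_s$. These are all the poles near $\zeta=0$, so \eqref{eq:loc2} holds.

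At $y=0$, the order of $\Psi_k$ on $\mathcal P_\bn$ is the right-hand side of \eqref{eq:ord}.

\emph{Step 2: the quiver Hecke algebra.} Let $\mathcal R$ be the completed quiver Hecke algebra of $J$ in degree $\gamma$. It acts faithfully on $\bigoplus_{\mathbf j}\C[[y]]e(\mathbf j)$, where $\mathbf j$ runs over the words of degree $\gamma$ \cite{R}. The crossing of two equal colours acts as a divided difference. The crossing of two different colours acts as the transposition, multiplied by the difference of the two variables if the colours are adjacent and the left one has the larger node.

A configuration $\bn$ defines a word $\mathbf j$, and $\mathcal P_\bn$ is the image of the symmetrizing idempotent $e_\bn\in e(\mathbf j)\mathcal Re(\mathbf j)$. Consider the coefficient in $x_k^\pm[f]$. Up to units, its numerator is the product of the $y_s-y_{s'}$ over the $s'\in S^\pm$ of adjacent colour lying between $k$ and $k^+$. Up to units, its denominator is the product of the $y_s-y_{s'}$ over the other particles at the arrival position. So $x_k^\pm[f]$ is the composite of four maps: an inclusion of symmetric series, the crossings that move $s$, multiplication by $f(y_s)$ times a unit, and divided differences. It is therefore an element of $\mathcal R$. By faithfulness, \eqref{eq:loc1} and \eqref{eq:loc2} hold in $\mathcal R$.

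By \cite{VV2,R}, there is a finite-dimensional simple $\mathcal R$-module $L$ with $\dim e(\mathbf j)L=\phi_b(F_{j_1}F_{j_2}\cdots)$, on which the $y_s$ are nilpotent. Then $V=\bigoplus_\bn e_\bn L$ is an $\Omega$-module for $\Omega=\Z$, and
\begin{equation}\label{eq:dim}
\dim e_\bn L=\phi_b\Big(\prod_kF_k^{n_k}/n_k!\Big)\,,
\end{equation}
where the product is in increasing order of $k$.

\emph{Step 3: $V$ is simple.} Let $W=\bigoplus_\bn W_\bn$ be a submodule. Call a configuration \emph{sparse} if any two of its particles are more than $2P$ apart. In a sparse configuration, moving $s$ one step and back acts as $f(y_s)$ times a unit. So $W_\bn$ is stable under all the $y_s$.

A step in which a particle meets no other particle acts as a unit. So, for sparse $\bn$, the subspace $W_\bn\subseteq e(\mathbf j)L$ depends only on the word $\mathbf j$. Call it $W(\mathbf j)$. Now move a particle past its right neighbour, keeping the others far away. This acts as the corresponding crossing, multiplied on both sides by units. For equal colours, the two particles merge by a divided difference and then separate by an inclusion. Hence $\bigoplus_{\mathbf j}W(\mathbf j)$ is an $\mathcal R$-submodule of $L$, so it is $0$ or $L$.

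Any configuration can be made sparse by moving its particles to the right, starting with the rightmost one, without meeting other particles. Each such step is an inclusion times a unit, so it is injective. The reverse step $x_k^-[\zeta^{n_k-1}]$ is surjective, because the iterated divided difference of $y_s^{n_k-1}$ is $\pm1$. It follows that $W=0$ or $W=V$.

\emph{Step 4: truncation.} By lemma \ref{lem:omega}.ii, the configurations supported in $(-\infty,c]$ span a simple module for $\Omega=\{k:k^+\leq c\}$. It has a maximal degree. All its configurations arise from the top one by moving particles to the left. By \eqref{eq:dim} and (B1), the top configuration is thus the right string datum $\bn$ of $b$.

If $\bn$ is not supported in $[a,c]$, then no configuration supported in $[a,c]$ occurs, and $\phi_b(t)=0$. Otherwise, by lemma \ref{lem:omega}.ii again, the configurations supported in $[a,c]$ span a simple module for $\Omega=\{k:a\leq k,\ k^+\leq c\}$. Its character is $\phi_b(t)$, by \eqref{eq:dim}. On its top line, $\Psi_k$ has order $\ord_k(t^\bn)$. Lemma \ref{lem:omega}.i and \eqref{eq:dict} now give $\phi_b(t)=X_{[a,c]}(t^\bn)$.
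\end{proof}

\end{document}
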